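\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\tl}{\mathfrak t}
\newcommand{\ch}{\mathfrak m}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
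\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dens}{\overline{\operatorname{dens}}}

\title[Localization for arbitrary power-law hopping]
{Localization and Sharp Eigenfunction Decay for the One-Dimensional
Anderson Model with Arbitrary Power-Law Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the operator
\[
(H_\omega u)(n)=\sum_{m\ne n}\frac{u(m)}{|n-m|^r}+V_n(\omega)u(n)
\]
on $\ell^2(\Z)$, where the $V_n$ are i.i.d.\ with an absolutely continuous law,
compactly supported if $r\le1$. We prove that the spectrum is almost surely
simple and pure point for every $r>0$, at any disorder strength. Localization at
arbitrary disorder was previously known for $r>3/2$. We also determine the decay of
every eigenfunction $\psi$. For $\tau>0$,
\[
\sum_{n\in\Z}(1+|n|)^{2\tau}|\psi(n)|^2<\infty
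\quad\Longleftrightarrow\quad \tau<|r-1|,
\]
while at typical sites $|\psi(n)|$ is of order $|n|^{-r}$ for $r>1$,
$|n|^{-1}\log^{-2}|n|$ for $r=1$, and $|n|^{r-2}$ for $r<1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $r>0$. This paper concerns the random operator $H=H_\omega=T+V$ given by
\begin{equation}\label{eq:model}
(H_\omega u)(n)=\sum_{m\ne n}|n-m|^{-r}u(m)+V_n(\omega)u(n),
\end{equation}
where the $V_n$ are independent with a common law $\mu(dv)=\varrho(v)\,dv$.
When $r\le1$ we assume that $\mu$ has compact support. Nothing else is required
of the density $\varrho$. The hopping term $T$ is the self-adjoint Fourier
multiplier whose symbol $\widehat T\in L^1(0,2\pi)$ has Fourier coefficients
$|n|^{-r}$ for $n\ne0$ and mean zero. It is bounded for $r>1$, and only bounded
below for $r\le1$. For $t\ge1$, put
\begin{equation}\label{eq:h}
h(t)=
\begin{cases}
t^{-r},&r>1,\\
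t^{-1}(1+\log t)^{-2},&r=1,\\
t^{r-2},&0<r<1.
\end{cases}
\end{equation}

Model \eqref{eq:model} is a long-range version of Anderson's model \cite{And}.
Yeung and Oono \cite{YO} conjectured from numerical evidence that the
eigenfunctions of such models decay at the rate of the hopping. For $1<r<3/2$,
studies of finite chains found extended states near one band edge at weak
disorder \cite{Rod,dM}. For $r<1$, Deng, Kravtsov, Shlyapnikov and Santos
\cite{DKSS} observed localized states with typical decay exponent $2-r$. Nosov,
Khaymovich and Kravtsov \cite{NKK} explained this duality $r\leftrightarrow2-r$
by inverting the hopping matrix.

Counting resonances suggests that an eigenfunction has two different decay
rates. Its size at a typical site at distance $N$ should be $h(N)$. Among the $N$
sites at that distance, however, one is resonant to accuracy $1/N$, and there the
size should be $Nh(N)$. These peaks are summable over dyadic $N$ for every $r>0$,
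though only by a logarithmic margin at $r=1$.

At large disorder and for $r>1$, localization goes back to Aizenman and
Molchanov \cite{AM}. Jiang and Shi \cite{JS2} recently treated general kernels
and H\"older continuous laws in any dimension. For a bounded density on $\Z$ they
obtain weighted $\ell^1$ decay of any fixed order less than $r-1$, again at
large disorder. At arbitrary disorder, Jak\v{s}i\'c and Molchanov \cite{JM}
proved pure point spectrum for $r>8$. The best previous result is that of Jiang
and Shi \cite{JS1}: for $r>3/2$ and a uniform law, there is an orthonormal
eigenbasis with weighted $\ell^2$ decay of every order $\tau<r-3/2$. For a
related model with multiplicative disorder, Ammari and Qiu \cite{AQ} excluded
absolutely continuous spectrum for regular kernels decaying as slowly as
$|n|^{-1}\log^{-\beta}|n|$, $\beta>1$. They left open whether the spectrum is
pure point.

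We remove the restriction on $r$ in \cite{JS1}, allow general densities, and
prove that both rates predicted above are correct. In particular, the band-edge
states of \cite{Rod,dM} produce no continuous spectrum in infinite volume.

\subsection{Main result}
Let $\ell^2_\tau$ be the space of sequences with
$\sum_n(1+|n|)^{2\tau}|u(n)|^2<\infty$. The upper density of $X\subset\Z$ is
$\dens X=\limsup_{N\to\infty}|X\cap[-N,N]|/(2N)$.

\begin{theorem}\label{thm:main}
Let $r>0$. Almost surely, the operator \eqref{eq:model} has pure point spectrum,
all its eigenvalues are simple, and every eigenfunction $\psi$ has the following
properties.
\begin{enumerate}
\item[(i)] For every $\beta>1$ there is $C=C(\psi,\beta)$ such that
\[
\Bigl(\sum_{N\le|n|\le2N}|\psi(n)|^2\Bigr)^{1/2}\le CNh(N)(\log N)^\beta,
\qquad N\ge2.
\]
\item[(ii)] This fails for $\beta=1$, even pointwise:
\[
\limsup_{n\to+\infty}\frac{|\psi(n)|}{nh(n)\log n}=\infty.
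\]
\item[(iii)] At typical sites, $|\psi(n)|$ is comparable to $h(|n|)$:
\[
\lim_{K\to\infty}\dens\Bigl\{n\ne0:\frac{|\psi(n)|}{h(|n|)}\notin[K^{-1},K]\Bigr\}=0.
\]
\end{enumerate}
In particular, for $\tau>0$, one has $\psi\in\ell^2_\tau$ if and only if
$\tau<|r-1|$.
\end{theorem}

Thus, for $r>1$, the Yeung--Oono law holds at typical sites but is false as a
uniform bound. Part (iii) also proves the duality of \cite{DKSS}. The same proof
covers the fractional Anderson model.

\begin{corollary}\label{cor:fractional}
Let $0<\alpha<1$ and let $\mu$ be absolutely continuous. The conclusions of
Theorem~\ref{thm:main} hold for $(-\Delta)^\alpha+V$ on $\ell^2(\Z)$, with
$r=1+2\alpha$.
\end{corollary}

Our Green-function estimates hold for almost every energy, with constants that
depend on the energy. We make no claim about dynamical localization or about
singular single-site laws. The proof also uses the regularity of the hopping
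kernel, and not only its size.

\subsection{Main ideas of the proof}
For $r\le1$ we apply the inversion of \cite{NKK}, so that in all cases the
hopping has size $h$. The coupling across a spatial cut is then trace class. As
in \cite{AQ}, this follows from two summations by parts. We write the coupling in
terms of explicit Hilbert--Schmidt operators built from partial sums.

Like \cite{JS1}, we control resonances by the Hilbert--Schmidt weak-$L^1$ bound
of \cite{AENSS}. In \cite{JS1} it is applied to the disorder at a fixed energy.
This costs an $\ell^{4/3}$ norm of the columns of the factors, which is finite
only for $r>3/2$. We apply it to the energy, which costs only the
Hilbert--Schmidt norm. The Simon--Wolff criterion \cite{SW} permits a null set of
exceptional energies. Discarding energies in this way is in the spirit of
Kirsch, Molchanov and Pastur \cite{KMP}.

Random barriers, as in \cite{SS,JM,JS1}, show that long boxes transmit little,
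without a useful rate. We obtain a rate from a multiscale induction of
Fr\"ohlich--Spencer type \cite{FS}. It uses independence at fixed energy and
discards a summable set of energies along the scales. Its output is a screened
cut on each side of every large dyadic shell. A scalar recursion over the shells
then gives square-summability of the Green function.

Averaging over the position of the cut improves this to the sharp bound (i). It
also gives the asymptotic formula $G(n,0)\approx-J(n)m_nm_0$, where $J$ is the
summable hopping and $m_n=\sum_xG(x,n)$. We show that $m_n\ne0$, which yields
(iii). Part (ii) follows from a second-moment count of resonant sites, modeled
on the argument of Aizenman and Warzel \cite{AW}.

\subsection{Organization of the paper}
Section~\ref{sec:key} contains the notation and the basic estimates.
Section~\ref{sec:barriers} constructs the barriers, and Section~\ref{sec:msa}
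carries out the multiscale induction. Upper and lower bounds on the Green
function are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.
Section~\ref{sec:spectral} transfers them to eigenfunctions. Two technical
proofs are deferred to Appendices~\ref{app:kernel} and~\ref{app:cut}.

\section{Notation and key estimates}\label{sec:key}

\subsection{Notation and conventions}
\begin{itemize}
\item Spatial intervals are subsets of $\Z$, and $P_X$ is multiplication by the
indicator of $X$. We set
\[
B_L(y)=(y-L,y+L],\qquad \Lambda_k=B_{2^k}(0),\qquad
\Sigma_0=\Lambda_0,\qquad \Sigma_k=\Lambda_k\setminus\Lambda_{k-1}.
\]
\item The function $th(t)$ is nonincreasing, and $h(2t)\ge ch(t)$. We put
$h_k=h(2^k)$, $\eps_k=2^kh_k$ and $\tl(L)=\sum_{d\ge L}h(d)$. For every $r>0$,
\begin{equation}\label{eq:tails}
\eps_k\le Ck^{-2},\qquad \tl(L)\le C(1+\log L)^{-1}.
\end{equation}
\item The pairing $(f,g)=\sum_nf(n)g(n)$ is bilinear. We write $\|\cdot\|$ for
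the $\ell^2$ norm and the operator norm, and $\|\cdot\|_{\HS}$ for the
Hilbert--Schmidt norm. For operators with the same domain, $M\oplus M'$ is the
map $w\mapsto(Mw,M'w)$.
\item The probability space is $\Omega=(\supp\mu)^\Z$ with the product measure
$\PP$. The shift $S$ is defined by $V_n(S\omega)=V_{n+1}(\omega)$.
\item A sequence $(a_n)$ tends to zero \emph{in density} if
$\dens\{n:|a_n|>\epsilon\}=0$ for every $\epsilon>0$.
\item We work in a compact energy interval $\cI$, chosen in
Section~\ref{sec:barriers}. Statements about almost every $(E,\omega)$ refer to
$\Leb\otimes\PP$ on $\cI\times\Omega$, and we use Fubini's theorem freely.
Constants $c,C$ may depend on $r$, $\mu$ and the data fixed in
Section~\ref{sec:barriers}. Constants implicit in $O(\cdot)$ and $o(\cdot)$ may
also depend on $(E,\omega)$.
\end{itemize}

\subsection{Reduction to summable hopping}
If $r>1$, set
\[
J=T,\qquad D(v,z)=v-z,\qquad U=1.
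\]
If $r\le1$, choose $c_0$ so large that $T+c_0\ge1$, and $c_0+E-v\ge2$ for all
$E\in\cI$ and $v\in\supp\mu$. Then set
\[
J=-(T+c_0)^{-1},\qquad D(v,z)=(c_0+z-v)^{-1},\qquad U=\diag(c_0+z-V_n).
\]
In both cases put $D_n=D(V_n,z)$ and
\[
A=A(z)=J+\diag(D_n),\qquad G(z)=A(z)^{-1}.
\]
For $E\in\cI$, the map $v\mapsto D(v,E)$ is bi-Lipschitz on an open interval
containing $\supp\mu$. For $r\le1$ we have $AU=(T+c_0)^{-1}(H-z)$ on the domain
of $H$. Hence, for $z\in\cI\cup(\C\setminus\R)$ outside $\sigma(H)$,
\begin{equation}\label{eq:dual}
G(z)=U+U(H-z)^{-1}U\qquad(r\le1).
\end{equation}
For every $r>0$ and $z=E\in\cI$,
\begin{equation}\label{eq:dictionary}
H\psi=E\psi\ \Longrightarrow\ AU\psi=0,\qquad\quad
\delta_x\in\Ran A\ \Longrightarrow\ \delta_x\in\Ran(H-E).
\end{equation}
Indeed, if $r\le1$ and $Au=\delta_x$, then
$\phi=(T+c_0)^{-1}u=U^{-1}u-\delta_x$ satisfies $(H-E)\phi=u-U\phi=U\delta_x$.

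\begin{lemma}\label{lem:kernel}
The symbol $\widehat T$ is even and smooth away from $2\pi\Z$, and
$\widehat T'<0$ on $(0,\pi)$. The operator $J$ is convolution with a real even
sequence $J(n)$ satisfying
\[
|J(n)|+n^2|J(n+2)-2J(n+1)+J(n)|\le Ch(n),\qquad n\ge1.
\]
Moreover, $J(n)\ge ch(n)$ for all large $n$.
\end{lemma}

The proof is in Appendix~\ref{app:kernel}.

\subsection{Averaging over the energy}
We use the following form of \cite[Lemma~3.1]{AENSS}. If $H_0$ is self-adjoint
and $M_1,M_2$ are Hilbert--Schmidt, then $M_1(H_0-E-i\eta)^{-1}M_2^*$ converges
in Hilbert--Schmidt norm as $\eta\downarrow0$, for almost every $E$. The norm of
the limit exceeds $K\|M_1\|_{\HS}\|M_2\|_{\HS}$ on a set of measure at most
$C_{\rm W}/K$, where $C_{\rm W}$ is an absolute constant.

For a finite interval $I$, let $G_I(z)$ be the inverse of $P_IA(z)P_I$ on
$\ell^2(I)$, extended by zero. It exists for all but finitely many $z\in\cI$.
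Put $G_\Z=G$.

\begin{lemma}\label{lem:weak}
Fix $\omega$, and let $I$ be a finite interval or $\Z$. Let $M_1,M_2$ be
Hilbert--Schmidt operators defined on $\ell^2(\Z)$ and independent of $E$. Then
$M_1G_IM_2^*:=\lim_{\eta\downarrow0}M_1G_I(E+i\eta)M_2^*$ exists in norm for
almost every $E\in\cI$, and
\begin{gather}
\Leb\bigl\{E\in\cI:\|M_1G_IM_2^*\|>K\|M_1P_I\|_{\HS}\|M_2P_I\|_{\HS}\bigr\}
\le C/K,\label{eq:weak}\\
\int_\cI\|M_1G_IM_2^*\|^s\,dE\le C_s\|M_1\|_{\HS}^s\|M_2\|_{\HS}^s,
\qquad0<s<1.\label{eq:moment}
\end{gather}
\end{lemma}

\begin{proof}
For $r>1$, apply the quoted result to $P_IHP_I$. For $r\le1$, formula
\eqref{eq:dual} also holds for $G_I$, with $H$ replaced by the self-adjoint
operator $(-P_IJP_I)^{-1}-c_0+V$ on $\ell^2(I)$. Write $U=(c_0-V)+z$ and expand.
This gives one bounded term and four terms covered by the quoted result, with
coefficients $1,z,z,z^2$. Integrating \eqref{eq:weak} gives \eqref{eq:moment}.
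\end{proof}

Taking $s$ close to one, we obtain for any $\epsilon>0$
\begin{equation}\label{eq:summable}
\|M_k\|_{\HS}\|M_k'\|_{\HS}\le Ck^{-1-\epsilon}
\quad\Longrightarrow\quad
\sum_k\|M_kGM_k'^*\|<\infty\quad\text{for a.e. }E.
\end{equation}

\subsection{Factorization across spatial cuts}
The cut $y\in\Z$ separates the sites $y$ and $y+1$.

\begin{definition}
For $1\le R\le\infty$, let $\nu_R(d)=d^{-1}h(d)\min\{1,(R/d)^{1/2}\}$. For a
sequence $w$, define
\[
(F_y^Rw)(x)=\nu_R(|x-y|)^{1/2}\sum_{\min(x,y)<n\le\max(x,y)}w(n),
\qquad x\in\Z\setminus\{y\}.
\]
For $I=(a,b]$, put $F^R_{\partial I}=F_a^R\oplus F_b^R$. We omit the superscript
when $R=\infty$.
\end{definition}

The norm $\|F_y^Rw\|$ increases with $R$. Since $th(t)$ is nonincreasing,
\begin{equation}\label{eq:column}
\|F_y^R\delta_n\|^2=\sum_{d'\ge d}\nu_R(d')\le2h(d)\min\{1,(R/d)^{1/2}\},
\qquad d=|n-y-\tfrac12|+\tfrac12.
\end{equation}
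Summing over $n$ gives
\begin{equation}\label{eq:HS}
\|F_y^R\|_{\HS}\le C,\qquad
\|F_y^RP_{B_L(y)^c}\|_{\HS}^2\le C\sum_{L\le d\le R}h(d)\quad(2L\le R\le\infty).
\end{equation}
Here the terms with $d>R$ contribute at most
$CRh(R)\le C\sum_{R/2\le d\le R}h(d)$.

\begin{lemma}\label{lem:cut}
Let $f,g\in\ell^2(\Z)$, and let $I$ be a finite interval with $|I|\le R$. Then
\begin{align}
|(P_{(-\infty,y]}f,JP_{(y,\infty)}g)|&\le C\|F_yf\|\,\|F_yg\|,\label{eq:halfcut}\\
|(P_If,JP_{I^c}g)|+|(f,[P_I,J]g)|&\le C\|F^R_{\partial I}f\|\,\|F^R_{\partial I}g\|.
\label{eq:cut}
\end{align}
\end{lemma}

The proof is in Appendix~\ref{app:cut}.

\subsection{Boundary values and resolvent estimates}
Let $\cX$ be the space of all sequences $w$ with $\|w\|_\cX:=\|F_0w\|<\infty$.
The map $F_0:\cX\to\ell^2(\Z\setminus\{0\})$ is unitary, and finitely supported
sequences are dense in $\cX$. By \eqref{eq:HS}, the inclusion
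$\ell^2\subset\cX$ is Hilbert--Schmidt. The pairing $(\cdot,\cdot)$ identifies
the dual $\cX'$ with a subspace of $\ell^2$.

Call an operator with real matrix \emph{admissible} if it is bounded from $\cX$
to an $\ell^2$ space. Its restriction to $\ell^2$ is then Hilbert--Schmidt, and
the adjoint of this restriction maps into $\cX'$. Each $F_y^R$ is admissible,
because partial sums based at $y$ and at $0$ agree up to sign and an additive
constant, and the weights are summable and comparable. For finite $I$, the
projections $P_I$ and $P_{I^c}$ are bounded on $\cX$. By \eqref{eq:cut} with
$I=\{n\}$, the functional $w\mapsto(Aw)(n)$ extends continuously to $\cX$. This
defines the sequence $Aw$ for $w\in\cX$.

By Lemma~\ref{lem:weak} with $M_1=M_2=F_0$, the operators
$G(E+i\eta):\cX'\to\cX$ converge in norm for almost every $(E,\omega)$. From now
on $G$ denotes the limit, $A=A(E)$, and $G(x,y)=(\delta_x,G\delta_y)$. Passing to
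the limit gives $AGg=g$ and $(f,Gg)=(g,Gf)$ for $f,g\in\cX'$. In particular,
$\|M_1GM_2^*\|=\|M_2GM_1^*\|$ for admissible $M_1,M_2$.

\begin{lemma}\label{lem:resolvent}
Let $I$ be a finite interval with $|I|\le R$. If $G_I$ exists and $w\in\cX$, then
\begin{equation}\label{eq:poisson}
\|F_y^Rw\|\le\|F_y^RP_{I^c}w\|+\|F_yG_IAw\|
+C\|F_yG_IF_{\partial I}^*\|\,\|F^R_{\partial I}w\|.
\end{equation}
If $G$ exists, $f\in\cX'$ vanishes on $I$, and $g$ is supported in $I$, then
\begin{equation}\label{eq:wronskian}
|(f,Gg)|\le C\|F^R_{\partial I}Gf\|\,\|F^R_{\partial I}Gg\|.
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $w$ finitely supported. Then
$P_Iw=G_IAw-G_IJP_{I^c}w$. For a unit vector $\be$, estimate
$(\be,F_yG_IJP_{I^c}w)=(G_IF_y^*\be,JP_{I^c}w)$ by \eqref{eq:cut}. This proves
\eqref{eq:poisson}. For nonreal $z$, the identity
$G(z)P_I-P_IG(z)=G(z)[P_I,J]G(z)$ gives
$(f,G(z)g)=(G(z)f,[P_I,J]G(z)g)$. Apply \eqref{eq:cut} and let
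$\im z\downarrow0$.
\end{proof}

\section{Random barriers and the initial scale}\label{sec:barriers}

We first open a spectral gap by Bragg reflection. A different construction is
given in \cite[Theorem~4.1]{JM}. The one below works even if $\supp\mu$ contains
no interval.

\begin{lemma}\label{lem:gap}
For all but finitely many $E_*\in\R$, there is a bounded potential
$V^*:\Z\to\supp\mu$ with $E_*\notin\sigma(T+V^*)$.
\end{lemma}

\begin{proof}
Let $v_0$ be a Lebesgue density point of $\supp\mu$, and put $e=E_*-v_0$. If
$e\notin\sigma(T)$, take $V^*\equiv v_0$. Otherwise, apart from at most three
values of $e$, we have $e=\widehat T(\varphi_0)$ with
$\varphi_0\in(0,\pi)\setminus\{\pi/2\}$. For small $\epsilon>0$, consider
\[
Y=T-e+2\epsilon\cos(2\varphi_0n).
\]
Let $\Pi$ be the Fourier projection onto the two arcs
$|\varphi\mp\varphi_0|\le\epsilon^{2/3}$. Outside these arcs,
$|\widehat T-e|\ge c\epsilon^{2/3}$ by Lemma~\ref{lem:kernel}. So the compression
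of $Y$ to $\ker\Pi$ has an inverse of norm at most $C\epsilon^{-2/3}$.

Since $3\varphi_0\not\equiv\pm\varphi_0\pmod{2\pi}$, the compression to
$\Ran\Pi$ is the direct integral, over $|t|\le\epsilon^{2/3}$, of the matrices
\[
\begin{pmatrix}\widehat T(\varphi_0+t)-e&\epsilon\\
\epsilon&\widehat T(-\varphi_0+t)-e\end{pmatrix}
=\begin{pmatrix}at&\epsilon\\\epsilon&-at\end{pmatrix}+O(\epsilon^{4/3}),
\qquad a=\widehat T'(\varphi_0).
\]
The matrix on the right has eigenvalues $\pm(a^2t^2+\epsilon^2)^{1/2}$.
Eliminating $\ker\Pi$ adds a Schur correction of norm at most
$C\epsilon^2\epsilon^{-2/3}=C\epsilon^{4/3}$. Hence $\|Y^{-1}\|\le C/\epsilon$.

Because $v_0$ is a density point, every point of
$[v_0-2\epsilon,v_0+2\epsilon]$ lies within $o(\epsilon)$ of $\supp\mu$. Let
$V_n^*$ be a point of $\supp\mu$ nearest to $v_0+2\epsilon\cos(2\varphi_0n)$.
Then $T+V^*-E_*=Y+o(\epsilon)$ is invertible for small $\epsilon$.
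\end{proof}

Fix such $E_*$ and $V^*$, and set
\begin{equation}\label{eq:window}
g_0=\tfrac13\dist(E_*,\sigma(T+V^*)),\qquad\cI=[E_*-g_0,E_*+g_0].
\end{equation}
Countably many of these intervals cover $\R$ up to a finite set. Define
\[
\vartheta_L(y)=\|F_yG_{B_L(y)}F^*_{\partial B_L(y)}\|,
\]
with value $+\infty$ if the inverse does not exist. This quantity depends only
on $E$ and the potential in $B_L(y)$. For $N\ge8$, put
\[
\cZ_N^\pm=\{x:5N/8\le\pm x\le3N/4\},\qquad
W_N=G_{B_N(0)}F^*_{\partial B_N(0)},
\]
so that $\vartheta_N(0)=\|F_0W_N\|$. For every interval $I\subset[-3N/4,3N/4]$,
the definition of $W_N$ and \eqref{eq:column} give
\begin{equation}\label{eq:source}
P_IAW_N=P_IF^*_{\partial B_N(0)},\qquad
\|F_{\partial B_N(0)}P_I\|_{\HS}^2\le C\tl(N/4).
\end{equation}

\begin{lemma}\label{lem:twocuts}
Fix $\omega$, $K\ge1$ and $y_\pm\in\cZ_N^\pm$. Outside a set of energies of
measure $C/K$,
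\[
\vartheta_N(0)\le CK\bigl(\tl(N/4)^{1/2}+\|F_{y_-}W_N\|+\|F_{y_+}W_N\|\bigr).
\]
\end{lemma}

\begin{proof}
Let $I=(y_-,y_+]$. By \eqref{eq:poisson} and \eqref{eq:source},
\[
\|F_0W_N\|\le\|F_0P_{I^c}W_N\|+\|F_0G_IF^*_{\partial B_N(0)}\|
+C\|F_0G_IF^*_{\partial I}\|\,\|F_{\partial I}W_N\|.
\]
Apply \eqref{eq:weak} to the first three norms on the right, using
\eqref{eq:HS} and \eqref{eq:source}.
\end{proof}

\begin{proposition}\label{prop:initial}
As $N\to\infty$, $\vartheta_N(0)\to0$ in measure on $\cI\times\Omega$.
\end{proposition}

\begin{proof}
Let $L$ be a multiple of $4$. Call $B=B_L(y)$ a \emph{barrier} if
$|V_{y+n}-V_n^*|<g_0$ for all $n\in B_L(0)$. This has positive probability,
independent of $y$.

Given a barrier, replace $V_{y+n}$ by $V_n^*$ outside $B$, and let $\widetilde A$
be the resulting version of $A$. By \eqref{eq:window} and \eqref{eq:dual},
$\widetilde G=\widetilde A^{-1}$ has norm at most $C$ for all $E\in\cI$. Choose a
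$(4/L)$-Lipschitz function $0\le\chi\le1$ that equals $1$ on $B_{L/4}(y)$ and $0$
on $B_{L/4}(y\pm L)$. Since
$[\chi,\widetilde G]=\widetilde G[J,\chi]\widetilde G$, Schur's test gives
\[
\|P_{B_{L/4}(y)}\widetilde GP_{B_{L/4}(y\pm L)}\|
\le C\sum_{d\ge1}h(d)\min\{1,d/L\}.
\]
Together with \eqref{eq:HS}, this yields
$\|F_y\widetilde GF^*_{\partial B}\|\le\gamma_L$, with a deterministic
$\gamma_L\to0$. Next, $\widetilde AP_Bw=P_BAw+[J,P_B]w$. By \eqref{eq:cut},
\[
\|F_yW_N\|\le\|F_yP_{B^c}W_N\|+C\|P_BAW_N\|+C\gamma_L\|F_{\partial B}W_N\|.
\]
If $B\subset\cZ_N^\pm$, then \eqref{eq:weak}, \eqref{eq:HS} and
\eqref{eq:source} bound the right side by $CK(\tl(L)^{1/2}+\gamma_L)$, outside a
set of energies of measure $C/K$.

For fixed $L$, the probability that each of $\cZ_N^\pm$ contains a barrier tends
to one as $N\to\infty$. The positions of the barriers do not depend on $E$. Thus
Lemma~\ref{lem:twocuts} gives
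$\vartheta_N(0)\le CK^2(\tl(L)^{1/2}+\gamma_L)$ outside a subset of
$\cI\times\Omega$ of measure at most $C/K$, for all large $N$. Choose first $K$
and then $L$ large.
\end{proof}

\section{Multiscale analysis and screened cuts}\label{sec:msa}

\begin{definition}
Let $0<\theta\le1$. A cut $y$ is \emph{$(L,\theta)$-screened} if
$\vartheta_L(y+iL)\le\theta$ for $i=-1,0,1$. For $R\ge2L$, define the
deterministic admissible operator
\[
\Xi^R_{y,L,\theta}=\bigoplus_{|i|\le1}
\bigl(F^R_{y+iL}P_{B_L(y+iL)^c}\oplus\theta^2F^R_{y+2iL}\bigr).
\]
\end{definition}

By \eqref{eq:HS},
\begin{equation}\label{eq:XiHS}
\|\Xi^R_{y,L,\theta}\|_{\HS}^2\le C\Bigl(\theta^4+\sum_{L\le d\le R}h(d)\Bigr).
\end{equation}
If $y$ is screened, apply \eqref{eq:poisson} in $B_L(y)$ and then in
$B_L(y\pm L)$. For $w\in\cX$ this gives
\begin{equation}\label{eq:screen}
\|F_y^Rw\|\le C\|\Xi^R_{y,L,\theta}w\|
+C\sum_{|i|\le1}\|F_{y+iL}G_{B_L(y+iL)}Aw\|.
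\end{equation}

Let $N\ge10^4L$ be a power of two. The \emph{candidates} for the pair $(L,N)$
are the $400$ cuts $\pm(5N/8+4iL)$, $1\le i\le200$. The boxes $B_{2L}(y)$ around
them are disjoint and lie in $\cZ_N^\pm$. At fixed $E$, the candidates are
therefore screened independently. With $q=\PP(\vartheta_L(0)>\theta)$,
\begin{equation}\label{eq:trials}
\PP(\text{one of $\cZ_N^\pm$ contains no screened candidate})\le2(3q)^{200}.
\end{equation}

\begin{proposition}\label{prop:msa}
Let $L_j=2^{j^{100}}$. For almost every $E\in\cI$ and all $j\ge j_0(E)$,
\[
\PP\bigl(\vartheta_{L_j}(0)>j^{-30}\bigr)\le1/j.
\]
\end{proposition}

\begin{proof}
Fix an integer $a\ge0$; the constants below do not depend on it. Set
\[
\theta_i=i^{-40},\qquad q_i(E)=\PP\bigl(\vartheta_{L_{a+i}}(0)>\theta_i\bigr).
\]
Take $L=L_{a+i}$, $N=L_{a+i+1}$ and $K=i^4$. By \eqref{eq:tails} and
\eqref{eq:XiHS},
\[
\tl(L)^{1/2}+\|\Xi^\infty_{y,L,\theta_i}\|_{\HS}\le Ci^{-50}.
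\]

Fix $\omega$. Apply Lemma~\ref{lem:twocuts} to every pair of candidates of
opposite signs. For every candidate $y$ and $y'\in\{y,y\pm L\}$, also apply
\eqref{eq:weak} to
\[
\Xi^\infty_{y,L,\theta_i}W_N\qquad\text{and}\qquad
F_{y'}G_{B_L(y')}F^*_{\partial B_N(0)}.
\]
The number of applications is bounded, so the union of the exceptional energy
sets has measure at most $Ci^{-4}$. Outside this union, \eqref{eq:screen} and
\eqref{eq:source} give $\|F_yW_N\|\le CKi^{-50}$ for each
$(L,\theta_i)$-screened candidate. If there is one of each sign, then
\[
\vartheta_N(0)\le CK^2i^{-50}=Ci^{-42}\le\theta_{i+1},
\]
provided $i$ exceeds a constant. Let $\pi_i(E)$ be the probability that $E$ is
exceptional. By \eqref{eq:trials} and Fubini's theorem,
\[
q_{i+1}(E)\le2(3q_i(E))^{200}+\pi_i(E),\qquad\int_\cI\pi_i\,dE\le Ci^{-4}.
\]

Fix a large $i_0$. By Proposition~\ref{prop:initial}, choose $a$ so that
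$q_{i_0}\le2i_0^{-2}$ outside a set of measure $1/i_0$. By Markov's inequality,
$\pi_i\le i^{-2}$ for all $i\ge i_0$ outside a further set of measure $C/i_0$.
For the remaining energies, induction gives $q_i\le2i^{-2}$ for all $i\ge i_0$.
This implies the assertion for these energies, with $j=a+i$ large. Let
$i_0\to\infty$.
\end{proof}

From now on, $\kappa=1/200$.

\begin{proposition}\label{prop:shell}
There are deterministic admissible operators $\Xi_k$, $k\ge15$, independent of
$E$, with the following properties.
\begin{enumerate}
\item[(a)] $\|\Xi_k\|_{\HS}\le Ck^{-1/2-\kappa}$.
\item[(b)] If $w\in\cX$ vanishes on $\Sigma_k$, then
$\|\Xi_kw\|\le C\max\{\|F_yw\|:y\in\cZ^+_{2^k}\cup\cZ^-_{2^k}\}$.
\item[(c)] For almost every $(E,\omega)$ there is $k_0$ such that, if $k\ge k_0$,
$f\in\cX'$ vanishes on $\Lambda_k$, and $g$ is supported in $\Lambda_{k-1}$, then
\[
|(f,Gg)|\le C\|\Xi_kGf\|\,\|\Xi_kGg\|.
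\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j$ be the largest integer with $10^4L_j\le2^k$, so that
$j^{100}\le k\le(j+1)^{100}+14$. Put $R=2^{k+1}$ and $\theta=j^{-30}$. Let
$\Xi_k$ be the direct sum of $\Xi^R_{y,L_j,\theta}$ over the candidates $y$ for
$(L_j,2^k)$. By \eqref{eq:XiHS} and \eqref{eq:tails},
\[
\|\Xi_k\|_{\HS}^2\le Cj^{-120}+C\sum_{l=j^{100}}^{k+1}l^{-2}\le Cj^{-101},
\]
which is (a). All boxes and cuts in the definition of $\Xi_k$ lie in
$\cZ^\pm_{2^k}\subset\Sigma_k$, which gives (b).

For almost every $E$, Proposition~\ref{prop:msa} bounds the probability in
\eqref{eq:trials} by $Cj^{-200}\le Ck^{-2}$ for large $k$. By the Borel--Cantelli
lemma, almost surely there are screened candidates $y_-<0<y_+$ for all large $k$.
Apply \eqref{eq:wronskian} to $I=(y_-,y_+]$, and then \eqref{eq:screen} to $Gf$
and $Gg$. The last sum in \eqref{eq:screen} is zero, since $f$ and $g$ vanish on
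$\Sigma_k$. This proves (c).
\end{proof}

Let $M$ be admissible, and take $f=P_{\Lambda_k^c}M^*\be$ in (c), with $\be$ a
unit vector. For $k\ge k_0$ and $g$ supported in $\Lambda_{k-1}$, we obtain
\begin{equation}\label{eq:transfer}
\|MP_{\Lambda_k^c}Gg\|\le C\|MP_{\Lambda_k^c}G\Xi_k^*\|\,\|\Xi_kGg\|.
\end{equation}

\section{Decay of the Green function}\label{sec:upper}

\subsection{Square-summability}
For a sequence $w$, let $Q_jw$ be the vector consisting of $P_{\Sigma_j}w$, the
sum $\sum_{n\in\Sigma_j}w(n)$, and the numbers
\[
2^{-j/2}\sum_{n\in\Sigma_j,\ n\le x}w(n),\qquad x\in\Lambda_j.
\]
Then $Q_j=Q_jP_{\Sigma_j}$ is admissible and $\|Q_j\|_{\HS}^2\le C2^j$. Moreover,
\begin{equation}\label{eq:far}
\|F_yP_{\Sigma_j}w\|\le Ch(|y|)^{1/2}\|Q_jw\|,\qquad|y|\ge\tfrac54\,2^j.
\end{equation}
To see this, note that $(F_yP_{\Sigma_j}w)(x)=0$ unless $|x-y|\ge|y|/5$. For
$x\in\Lambda_j$, the weight is at most $C2^{-j}h(|y|)$, and the sum is one of the
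partial sums above or its complement in the full sum. For $x\notin\Lambda_j$,
every nonzero sum is the full sum, and the total weight of these terms is at most
$Ch(|y|)$.

Define a norm and, when it is finite, a \emph{charge} by
\[
\|w\|_*=\sum_{j\ge0}\|Q_jw\|,\qquad
\ch(w)=\lim_{k\to\infty}\sum_{n\in\Lambda_k}w(n).
\]
Both $\|w\|$ and $|\ch(w)|$ are at most $\|w\|_*$. For $g$ supported in
$\Lambda_{l-1}$, put
\[
\cN_l(g)=h_l^{-1/2}\|\Xi_lGg\|+\sum_{j\le l}\|Q_jGg\|.
\]

\begin{lemma}\label{lem:recursion}
For almost every $(E,\omega)$ there is $C_*<\infty$ such that, for all
$l\ge k_0$ and all $g$ supported in $\Lambda_{l-1}$,
\[
\|Gg\|_*+\sup_{k\ge l}h_k^{-1/2}\|\Xi_kGg\|\le C_*\cN_l(g).
\]
\end{lemma}

\begin{proof}
For $k\ge l$, set $a_k=h_k^{-1/2}\|\Xi_kGg\|$ and $b_k=\sum_{j\le k}\|Q_jGg\|$.
Let
\[
t_k=h_k^{1/2}\|Q_{k+1}G\Xi_k^*\|+\|\Xi_{k+1}P_{\Lambda_k^c}G\Xi_k^*\|.
\]
The corresponding products of Hilbert--Schmidt norms are at most
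$C\eps_k^{1/2}k^{-1/2-\kappa}$ and $Ck^{-1-2\kappa}$. So $\sum_kt_k<\infty$
almost everywhere, by \eqref{eq:tails} and \eqref{eq:summable}.

Proposition~\ref{prop:shell}(b) and \eqref{eq:far} give
$\|\Xi_{k+1}P_{\Lambda_k}Gg\|\le Ch_k^{1/2}b_k$. Use \eqref{eq:transfer} with
$M=\Xi_{k+1}$ and with $M=Q_{k+1}$. For some $C_1\ge1$ we obtain
\[
a_{k+1}\le C_1b_k+C_1t_ka_k,\qquad b_{k+1}\le b_k+C_1t_ka_k.
\]
Thus $\max\{a_k,C_1b_k\}$ grows by a factor of at most $1+C_1^2t_k$ at step $k$.
The product of all these factors is finite and independent of $l$ and $g$.
\end{proof}

In particular, for almost every $(E,\omega)$ we may define
\begin{equation}\label{eq:columns}
u_x=G\delta_x\in\ell^2(\Z),\qquad m_x=\ch(u_x),\qquad x\in\Z.
\end{equation}
Since $Au_x=\delta_x$ and $J$ is bounded, $u_x$ lies in the domain of $A$. The
self-adjoint operator $A$ thus has dense range and is injective. Hence $u_x$ is
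the unique $\ell^2$ solution of $Au=\delta_x$, and it is real. Since
$u_x(n)\to0$, translating the boxes in the definition of $\ch$ does not change
$m_x$. Therefore $m_x(\omega)=m_0(S^x\omega)$.

We record one more consequence of \eqref{eq:moment}. Let $M$ be Hilbert--Schmidt
and independent of $E$. Since $2^{l/2}\le Ch_l^{-1/2}l^{-1}$, for $0<s<1$ we have
\begin{equation}\label{eq:data}
\int_\cI\sup_{\|\be\|=1}\cN_l(P_{\Sigma_{l-1}}M^*\be)^s\,dE
\le C_s\bigl(h_l^{-1/2}l^{-1/2-\kappa}\|MP_{\Sigma_{l-1}}\|_{\HS}\bigr)^s.
\end{equation}

\subsection{Sharp upper bounds}
The next lemma screens a fixed cut at all large scales.

\begin{lemma}\label{lem:local}
For almost every $(E,\omega)$ there is $k_1$ such that, if $k\ge k_1$ and
$f\in\cX'$ vanishes on $\Lambda_k$, then
\[
\|F_0P_{\Lambda_{k-1}}Gf\|\le(k\eps_k)^{1/2}\|\Xi_kGf\|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:column}, $\|F_0P_{\Sigma_{l-1}}\|_{\HS}^2\le C2^lh_l$. Let
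$z_l=\sup_{\|\be\|=1}\cN_l(P_{\Sigma_{l-1}}F_0^*\be)$. For $s$ close to one,
\eqref{eq:data} shows that $\sum_l(z_l/\sqrt{l2^l})^s$ is integrable over $\cI$.
Hence $z_l=o(\sqrt{l2^l})$ almost everywhere. Apply Lemma~\ref{lem:recursion} to
each shell, treating the finitely many initial shells with $l=k_0$. This gives
\[
\|\Xi_kGP_{\Lambda_{k-1}}F_0^*\|
\le h_k^{1/2}\Bigl(O(1)+C_*\sum_{k_0\le l\le k}z_l\Bigr)
=o\bigl((k\eps_k)^{1/2}\bigr).
\]
Now use Proposition~\ref{prop:shell}(c) with $g=P_{\Lambda_{k-1}}F_0^*\be$.
\end{proof}

\begin{proposition}\label{prop:upper}
For almost every $(E,\omega)$ the following hold.
\begin{enumerate}
\item[(a)] The sequence $\xi_y=h(|y|)^{-1/2}\|F_y(u_0-m_0\delta_0)\|$, $y\ne0$,
tends to zero in density.
\item[(b)] For every $\beta>1$, $\|P_{\Sigma_k}u_0\|=O(k^\beta\eps_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Regular cuts.}
Let $Y_k=\{y:2^{k+2}\le|y|<2^{k+3}\}$. For $y\in Y_k$, let $\Xi_k^y$ be the
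translate of $\Xi_k$ by $y$, and define
\[
\Theta_y^R=F_y^RP_{(y+\Lambda_{k-1})^c}\oplus(k\eps_k)^{1/2}\Xi_k^y,\qquad
M_k^R=2^{-k/2}\bigoplus_{y\in Y_k}\Theta_y^R.
\]
By \eqref{eq:tails}, \eqref{eq:HS} and Proposition~\ref{prop:shell}(a),
\begin{equation}\label{eq:MHS}
\|M_k^\infty\|_{\HS}^2\le C/k,\qquad
\|M_k^{R}\|_{\HS}^2\le C\eps_k\quad\text{for }R=2^{k+4}.
\end{equation}
Call $y\in Y_k$ \emph{regular} if $k_1(E,S^y\omega)\le k$. By the ergodic
theorem, the proportion of regular cuts in $Y_k$ tends to one almost surely. If
$y$ is regular and $f\in\cX'$ vanishes on $y+\Lambda_k$, then
Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:regular}
\|F_yP_{y+\Lambda_{k-1}}Gf\|\le(k\eps_k)^{1/2}\|\Xi_k^yGf\|,\qquad
\|F_y^RGf\|\le\sqrt2\,\|\Theta_y^RGf\|.
\end{equation}

\smallskip\noindent\emph{Step 2. Proof of (a).}
Write $u_0=u'+u''$ with $u'=P_{\Lambda_k}u_0$, and put
$\sigma_j=\sum_{n\in\Sigma_j}u_0(n)$. Then
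\[
u'-m_0\delta_0=\sum_{j\le k}(P_{\Sigma_j}u_0-\sigma_j\delta_0)
-\sum_{j>k}\sigma_j\delta_0.
\]
Let $y\in Y_k$. By \eqref{eq:far} and \eqref{eq:column}, the image of the $j$th
term under $F_y$ has norm at most $Ch_k^{1/2}\|Q_ju_0\|$. For fixed $j\le k$,
that term is supported in $\Lambda_j$ and has sum zero, so this norm is
$O((2^{-k}h_k)^{1/2})$. Since $\|u_0\|_*<\infty$, dominated convergence gives
\[
\max_{y\in Y_k}\|F_y(u'-m_0\delta_0)\|=o(h_k^{1/2}).
\]

Now let $y$ be regular. Both $u'$ and $\delta_0$ vanish on $y+\Lambda_k$. The
first bound in \eqref{eq:regular}, with $f=\delta_0$, therefore gives
\[
\|F_yu''\|\le\sqrt2\,\|\Theta_y^\infty u''\|+(k\eps_k)^{1/2}\|\Xi_k^yu'\|.
\]
By Proposition~\ref{prop:shell}(b) and \eqref{eq:far},
$\|\Xi_k^yu'\|\le Ch_k^{1/2}\|u_0\|_*$. As $k\eps_k\to0$, the last term is
$o(h_k^{1/2})$, uniformly in $y$. By \eqref{eq:transfer},
\[
\Bigl(2^{-k}\sum_{y\in Y_k}\|\Theta_y^\infty u''\|^2\Bigr)^{1/2}
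=\|M_k^\infty u''\|\le C\|M_k^\infty P_{\Lambda_k^c}G\Xi_k^*\|\,\|\Xi_ku_0\|.
\]
The first norm on the right tends to zero by \eqref{eq:MHS} and
\eqref{eq:summable}. The second is $O(h_k^{1/2})$ by Lemma~\ref{lem:recursion}.
Chebyshev's inequality now proves (a).

\smallskip\noindent\emph{Step 3. Proof of (b).}
It suffices to treat rational $\beta$. Put $R=2^{k+4}$. By \eqref{eq:weak},
\eqref{eq:MHS} and the Borel--Cantelli lemma,
\[
\|M_k^RGP_{\Sigma_{k+5}}\|\le Ck^\beta(2^k\eps_k)^{1/2}
\]
for all large $k$. Let $f$ be a unit vector supported in $\Sigma_{k+5}$. It
vanishes on $y+\Lambda_k$ for every $y\in Y_k$. By Chebyshev's inequality,
$\|\Theta_y^RGf\|\le Ck^\beta(2^k\eps_k)^{1/2}$ for at least nine tenths of the
$y\in Y_k$. For large $k$, independently of $f$, we can choose among them regular
cuts $y_-<0<y_+$ with $\xi_{y_\pm}\le1$. Then \eqref{eq:wronskian} for
$I=(y_-,y_+]$ and \eqref{eq:regular} give
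\[
|(f,u_0)|\le Ck^\beta(2^k\eps_k)^{1/2}(1+|m_0|)h_k^{1/2}
=C(1+|m_0|)k^\beta\eps_k.
\]
Take the supremum over $f$, and use $\eps_k\le C\eps_{k+5}$.
\end{proof}

\begin{corollary}\label{cor:asymptotic}
For almost every $E$, the sequence
\[
\mathcal E_n=\frac{G(n,0)+J(n)m_nm_0}{h(|n|)},\qquad n\ne0,
\]
tends to zero in probability as $|n|\to\infty$, and almost surely in density.
\end{corollary}

\begin{proof}
We treat $n>0$; the other case is symmetric. Fix $0<\epsilon<1$. By
Proposition~\ref{prop:upper}(a), there is a least integer
$N_\epsilon(\omega)\ge10$ such that
\[
\#\{0<|y|\le N:\xi_y>\epsilon\}\le N/10\qquad\text{for all }N\ge N_\epsilon(\omega).
\]
Suppose $n\ge\max\{N_\epsilon(\omega),N_\epsilon(S^n\omega)\}$. Then some integer
$y\in[n/3,2n/3]$ satisfies both $\xi_y(\omega)\le\epsilon$ and
$\xi_{y-n}(S^n\omega)\le\epsilon$. With $P=P_{(-\infty,y]}$,
\[
G(n,0)=(u_n,PAu_0)-(Au_n,Pu_0)=(u_n,[P,J]u_0),\qquad
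(\delta_n,[P,J]\delta_0)=-J(n).
\]
Replace $u_0$ by $m_0\delta_0$ and $u_n$ by $m_n\delta_n$, and estimate the
errors by \eqref{eq:halfcut} and \eqref{eq:column}. The result is
\[
|\mathcal E_n|\le C\epsilon(1+|m_0|+|m_n|).
\]
The sequences $N_\epsilon(S^n\omega)$ and $m_n$ are stationary and finite. So
the condition on $n$ holds with probability tending to one and, by the ergodic
theorem, on a set of density one. Also, the event $|m_n|>\epsilon^{-1/2}$ has
probability and frequency $\PP(|m_0|>\epsilon^{-1/2})$. Let $\epsilon\to0$ along
a sequence.
\end{proof}

\section{Lower bounds and resonances}\label{sec:lower}

First, for almost every $(E,\omega)$,
\begin{equation}\label{eq:nonzero}
G(x,y)\ne0\qquad\text{for all }x,y\in\Z.
\end{equation}
We use the classical fact that a nonzero Herglotz function, or a nonzero
difference of two such functions, has nonzero boundary values almost everywhere
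\cite[Chapters~2--3]{Duren}. The function $(\delta_x,G(z)\delta_x)$ has positive
imaginary part for $\im z>0$. For $x\ne y$, the function
$(\delta_x,G(z)\delta_y)$ is a nonvanishing factor times the Cauchy transform of
the real spectral measure of $H$ for the pair $\delta_x,\delta_y$; see
\eqref{eq:dual}. Both vectors lie in the form domain of $H$, since
$\widehat T\in L^1$. The first moment of this measure is $T(x,y)\ne0$, so the
measure is nonzero. This proves \eqref{eq:nonzero}.

In this section we fix an energy $E$ for which \eqref{eq:nonzero} and the results
of Section~\ref{sec:upper} hold on a shift-invariant event $\Omega_E$ of
probability one. Suppose $\omega,\omega'\in\Omega_E$ differ only on a finite set
$X$, and let primes refer to $\omega'$. Since $A$ is injective,
\begin{equation}\label{eq:finite-rank}
u_x'=u_x-\sum_{y\in X}(D_y'-D_y)G'(y,x)u_y.
\end{equation}

\begin{lemma}\label{lem:dichotomy}
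Let $\cL$ be a Borel linear subspace of $\C^\Z$. Almost surely, either all $u_x$
belong to $\cL$ or none does.
\end{lemma}

\begin{proof}
Suppose $u_x\in\cL$ and $u_y\notin\cL$. If $\omega'\ne\omega$ differs from
$\omega$ only at $y$, then $u_x'\notin\cL$ by \eqref{eq:finite-rank} and
\eqref{eq:nonzero}. So, with the other variables fixed, the event
$\Omega_E\cap\{u_x\in\cL,\ u_y\notin\cL\}$ occurs for at most one value of $V_y$.
It therefore has probability zero.
\end{proof}

\begin{lemma}\label{lem:charge}
For almost every $(E,\omega)$, $m_x\ne0$ for all $x$.
\end{lemma}

\begin{proof}
Let $g_l=P_{\Sigma_{l-1}}A\delta_0$ for $l\ge1$. For $l\ge2$ this vector equals
$P_{\Sigma_{l-1}}J\delta_0$, so it does not depend on $E$, and
$\|g_l\|\le C(h_l\eps_l)^{1/2}$. By \eqref{eq:data} and \eqref{eq:tails},
$\int_\cI\cN_l(g_l)^s\,dE\le C_sl^{-3s/2}$. Taking $s>2/3$ and using
Lemma~\ref{lem:recursion}, we get $\sum_l\|Gg_l\|_*<\infty$ almost everywhere.
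Since $u_x\in\ell^2$,
\[
\sum_l(Gg_l)(x)=\sum_l(g_l,u_x)=(A\delta_0,u_x)=\delta_0(x).
\]
Thus $\sum_lGg_l=\delta_0$ in the norm $\|\cdot\|_*$, and $\sum_l\ch(Gg_l)=1$.
Each $\ch(Gg_l)$ is a finite linear combination of the $m_x$, so some $m_x$ is
nonzero. Apply Lemma~\ref{lem:dichotomy} to
$\cL=\{w:\|w\|_*<\infty,\ \ch(w)=0\}$.
\end{proof}

Taking $X=\{n\}$ in \eqref{eq:finite-rank} shows that
\[
u_n/G(n,n)\qquad\text{and}\qquad\zeta_n:=D_n-1/G(n,n)
\]
do not depend on $V_n$. Let $\mathcal V$ be the set of Lebesgue points $v$ of
$\varrho$ with $0<\varrho(v)<\infty$, so that $\mu(\mathcal V)=1$. Call the site
$n$ \emph{tunable} if $\zeta_n=D(v,E)$ for some $v\in\mathcal V$.

We will use the Kochen--Stone lemma \cite{KS}: if
$\sum_n\PP(\mathcal R_n)=\infty$ and
$\PP(\mathcal R_n\cap\mathcal R_{n'})\le C\PP(\mathcal R_n)\PP(\mathcal R_{n'})$
for $n\ne n'$, then infinitely many $\mathcal R_n$ occur with positive
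probability.

\begin{proposition}\label{prop:resonance}
For almost every $(E,\omega)$ such that $0$ is tunable,
\[
\limsup_{n\to+\infty}\frac{|G(n,0)|}{nh(n)\log n}=\infty.
\]
\end{proposition}

\begin{proof}
We may assume that, at the fixed energy $E$, the site $0$ is tunable with
positive probability. We show that the conclusion then holds almost surely.
Constants in this proof may depend on $E$.

\smallskip\noindent\emph{Step 1. Resonant events.}
For an integer $K$, let $\mathcal A_n$ be the event that
\begin{gather*}
\mu\{v:\varrho(v)\le K,\ |D(v,E)-\zeta_n|\le\eta\}\ge\eta/K
\qquad\text{for all }0<\eta\le1/K,\\
|G(x,n)|\le\tfrac12|G(n,n)|\qquad\text{whenever }|x-n|\ge K.
\end{gather*}
If $n$ is tunable, both conditions hold for all large $K$. The first follows from
the Lebesgue point property, and the second from $u_n\in\ell^2$. Fix $K$ such
that $2a:=\PP(\mathcal A_n)>0$; this probability does not depend on $n$.

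Let $\mathcal B_n=\{|G(0,n)|\ge bh(n)|G(n,n)|\}$. By
Corollary~\ref{cor:asymptotic}, Lemmas~\ref{lem:kernel} and~\ref{lem:charge}, and
stationarity, we can fix $b>0$ such that $\PP(\mathcal B_n)\ge1-a$ for all large
$n$. For large $n\in K\mathbb N$, set
\[
\eta_n=\frac1{n\log n\log\log n},\qquad
\mathcal R_n=\Omega_E\cap\mathcal A_n\cap\mathcal B_n\cap
\{\varrho(V_n)\le K,\ |D_n-\zeta_n|\le\eta_n\}.
\]
The events $\mathcal A_n$ and $\mathcal B_n$ do not depend on $V_n$. Integrating
over $V_n$ first gives
\begin{equation}\label{eq:first}
\PP(\mathcal R_n)\ge a\eta_n/K.
\end{equation}
On $\mathcal R_n$ we have $|G(n,n)|\ge1/\eta_n$, and hence
\begin{equation}\label{eq:peak}
|G(n,0)|\ge b\,nh(n)\log n\log\log n.
\end{equation}

\smallskip\noindent\emph{Step 2. Pair probabilities.}
Let $n\ne n'$ be large multiples of $K$, and let $\mathsf G$ be the
$2\times2$ submatrix of $G$ on $X=\{n,n'\}$. On
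$\mathcal R_n\cap\mathcal R_{n'}$ we have
$|\det\mathsf G|\ge\frac34|G(n,n)G(n',n')|$. The diagonal entries of
$\mathsf G^{-1}$ are therefore at most $\frac43\eta_n$ and $\frac43\eta_{n'}$ in
absolute value. For two configurations in this event that agree outside $X$,
\eqref{eq:finite-rank} gives
\[
\mathsf G'^{-1}-\mathsf G^{-1}=\diag(D_x'-D_x)_{x\in X}.
\]
So, with the other variables fixed, $(V_n,V_{n'})$ is confined to a rectangle
with sides $C\eta_n$ and $C\eta_{n'}$. Its density is at most $K^2$ on the event.
Hence
\begin{equation}\label{eq:second}
\PP(\mathcal R_n\cap\mathcal R_{n'})\le C\eta_n\eta_{n'}.
\end{equation}

\smallskip\noindent\emph{Step 3. A zero--one law.}
Let $\cL$ be the space of sequences that are $O(nh(n)\log n)$ as $n\to+\infty$.
Since $\sum\eta_n=\infty$ along $K\mathbb N$, the Kochen--Stone lemma and
\eqref{eq:first}--\eqref{eq:second} give $\PP(u_0\notin\cL)>0$. By
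Lemma~\ref{lem:dichotomy}, this event agrees almost surely with the
shift-invariant event that no $u_x$ belongs to $\cL$. By ergodicity, it has
probability one.
\end{proof}

\section{Spectral localization}\label{sec:spectral}

We need two facts from \cite{SW}. Let $H_0$ be self-adjoint on $\ell^2(\Z)$, and
let $\mu_{x,t}$ be the spectral measure of $\delta_x$ for $H_0+tP_{\{x\}}$.
\begin{itemize}
\item If $\delta_x\in\Ran(H_0-E)$ for almost every $E$, then $\mu_{x,t}$ is pure
point for Lebesgue-almost every $t$.
\item If $\Leb(X)=0$, then $\mu_{x,t}(X)=0$ for Lebesgue-almost every $t$.
\end{itemize}
The hypothesis of the first statement is equivalent to the usual condition
$\int(E'-E)^{-2}\mu_{x,0}(dE')<\infty$ for almost every $E$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. Pure point spectrum.}
Cover $\R$, up to a finite set, by countably many intervals \eqref{eq:window}.
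By \eqref{eq:columns} and \eqref{eq:dictionary}, almost surely
$\delta_x\in\Ran(H-E)$ for almost every $E\in\R$. Condition on $(V_n)_{n\ne x}$
and choose one value of $V_x$ for which this holds. Since $\mu$ is absolutely
continuous, the first fact shows that the spectral measure of $\delta_x$ is
almost surely pure point. This holds for every $x$, so $H$ has pure point
spectrum.

By the second fact, almost surely no eigenvalue lies in the finite uncovered set.
It remains to study the eigenvalues in one interval $\cI$.

\smallskip\noindent\emph{Step 2. The columns of $G$.}
For almost every $(E,\omega)$, the vector $u_0$ satisfies (i), by
Proposition~\ref{prop:upper}(b). By the ergodic theorem and
Lemma~\ref{lem:charge},
\[
\dens\{n:|m_n|\notin[K^{-1},K]\}=\PP(|m_0|\notin[K^{-1},K])\longrightarrow0
\qquad(K\to\infty).
\]
Hence $u_0$ satisfies (iii), by Corollary~\ref{cor:asymptotic} and
Lemma~\ref{lem:kernel}. If $0$ is tunable, then $u_0$ satisfies (ii), by
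Proposition~\ref{prop:resonance}. Properties (i)--(iii) are invariant under
translation. So there is a measurable set $\mathcal G\subset\cI\times\Omega$ of
full measure on which, for every $x$, the vector $u_x\in\ell^2$ satisfies (i) and
(iii), and also (ii) if $x$ is tunable.

\smallskip\noindent\emph{Step 3. Eigenfunctions.}
Let $\mathcal G_x$ be the set of pairs $(E,\omega)$ that belong to $\mathcal G$
after $V_x$ is replaced by $v$, for $\mu$-almost every $v$. This set has full
measure and does not depend on $V_x$. By the second fact, almost surely and for
every $x$, the spectral measure of $\delta_x$ gives no mass to
$\{E\in\cI:(E,\omega)\notin\mathcal G_x\}$. Also, almost surely
$V_x\in\mathcal V$ for every $x$. Fix such an $\omega$.

Let $H\psi=E\psi$ with $E\in\cI$, and choose $x$ with $\psi(x)\ne0$. Then $E$ is
an atom of the spectral measure of $\delta_x$, so $(E,\omega)\in\mathcal G_x$.
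Choose $\omega'\ne\omega$, differing from $\omega$ only at $x$, with
$(E,\omega')\in\mathcal G$. By \eqref{eq:dictionary}, $\phi=U\psi$ satisfies
$A'\phi=(D_x'-D_x)\phi(x)\delta_x$. Since $A'$ is injective,
\begin{equation}\label{eq:eigenfunction}
\phi=(D_x'-D_x)\phi(x)\,u_x'.
\end{equation}
The same identity holds for every eigenfunction with eigenvalue $E$, so $E$ is
simple. Evaluating \eqref{eq:eigenfunction} at $x$ gives
$\zeta_x'=D_x=D(V_x,E)$. Thus $x$ is tunable for $\omega'$, and $u_x'$ satisfies
(i)--(iii). The diagonal entries of $U$ are bounded above and away from zero, so
$\psi$ satisfies them too.

Finally, (i) gives $\psi\in\ell^2_\tau$ for $\tau<|r-1|$. If $\tau>0$ and
$\tau\ge|r-1|$, then (ii) shows that $n^\tau\psi(n)$ is unbounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fractional}]
For $r>1$, the only properties of $T$ used above are Lemma~\ref{lem:kernel} and
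the nonvanishing of its off-diagonal entries. The operator $-(-\Delta)^\alpha$
has symbol $-|2\sin(\varphi/2)|^{2\alpha}$. By \cite[Theorem~1.1]{CRSTV}, its
kernel at $n\ne0$ is $c_\alpha\Gamma(|n|-\alpha)/\Gamma(|n|+1+\alpha)$, with
$c_\alpha>0$. The second difference of this kernel at $n\ge1$ is a constant
multiple of $\Gamma(n-\alpha)/\Gamma(n+3+\alpha)$. Both properties therefore hold
with $r=1+2\alpha$. Apply the preceding proof to $-(-\Delta)^\alpha-V$.
\end{proof}

\appendix

\section{Proof of the kernel estimates}\label{app:kernel}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The Poisson kernel $\sinh t/(\cosh t-\cos\varphi)$ has Fourier coefficients
$e^{-|n|t}$. By Fubini's theorem, for every $r>0$,
\[
\widehat T(\varphi)=\frac1{\Gamma(r)}\int_0^\infty t^{r-1}
\Bigl(\frac{\sinh t}{\cosh t-\cos\varphi}-1\Bigr)dt.
\]
This function is integrable, even, and analytic near $(0,2\pi)$. Differentiation
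shows that $\widehat T'<0$ on $(0,\pi)$. For $r>1$ the bounds on $J(n)=n^{-r}$
are immediate.

Let $r\le1$. For small $\varphi>0$,
\[
\widehat T(\varphi)=a(\varphi)+
\begin{cases}
2\Gamma(1-r)\sin(\pi r/2)\,\varphi^{r-1},&r<1,\\
-2\log\varphi,&r=1,
\end{cases}
\]
where $a$ is even and real analytic near zero. For $r<1$ this is the expansion of
the polylogarithm \cite[(25.12.12)]{DLMF}. For $r=1$ it follows from
$\widehat T(\varphi)=-2\log(2\sin(\varphi/2))$.

Consequently, for small $t_0\in(0,1)$, the function $b=1/(\widehat T+c_0)$
extends analytically to the rectangle $0<\operatorname{Re}\varphi<2\pi$,
$0<\im\varphi<t_0$, and continuously to its closure. The symmetry
$b(2\pi-\varphi)=b(\varphi)$ gives $b(2\pi+it)=\overline{b(it)}$. Shifting the
contour, we find for $n\ge1$
\[
J(n)=-\frac1{2\pi}\int_0^{2\pi}b(\varphi)e^{in\varphi}\,d\varphi
=\frac1\pi\int_0^{t_0}\im b(it)\,e^{-nt}\,dt+O(e^{-nt_0}).
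\]
Since $a(it)$ is real, the expansion shows that $\im b(it)$ is positive for small
$t$. It is comparable to $t^{1-r}$ if $r<1$, and to $(1+\log(1/t))^{-2}$ if
$r=1$. In both cases it is comparable to $t^{-1}h(1/t)$. For $i=0,2$, the
integral
\[
\int_0^{t_0}t^{i-1}h(1/t)e^{-nt}\,dt
\]
is comparable to $n^{-i}h(n)$, as one sees by splitting it at $t=1/n$. Taking a
second difference in $n$ multiplies $e^{-nt}$ by $(1-e^{-t})^2\le t^2$. All the
stated bounds follow.
\end{proof}

\section{Proof of the factorization estimates}\label{app:cut}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
We may take $f,g$ finitely supported. Put $J_2(n)=J(n+2)-2J(n+1)+J(n)$. For
$p_0,q_0\ge1$, two telescoping sums give
\[
J(p_0+q_0-1)=\sum_{p\ge p_0}\sum_{q\ge q_0}J_2(p+q-1).
\]
Set $\Phi(p)=\sum_{y-p<n\le y}f(n)$ and $\Psi(q)=\sum_{y<n\le y+q}g(n)$. Then
\begin{equation}\label{eq:parts}
(P_{(-\infty,y]}f,JP_{(y,\infty)}g)=\sum_{p,q\ge1}J_2(p+q-1)\Phi(p)\Psi(q).
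\end{equation}
For $1\le\ell\le\infty$, let $\nu_\ell^+(p)=p^{-1}h(p)\max\{1,(p/\ell)^{1/2}\}$.
By Lemma~\ref{lem:kernel} and the monotonicity of $th(t)$,
\[
\frac{|J_2(p+q-1)|}{(\nu_\ell^+(p)\nu_\ell(q))^{1/2}}
\le\frac{Cpq}{(p+q)^3}\max\{1,q/p\}^{1/4}\le\frac C{p+q}.
\]
The matrix $(1/(p+q))_{p,q\ge1}$ is bounded on $\ell^2$, by Hilbert's inequality.
So the absolute value of \eqref{eq:parts} is at most
\begin{equation}\label{eq:hilbert}
C\Bigl(\sum_p\nu_\ell^+(p)|\Phi(p)|^2\Bigr)^{1/2}\|F_y^\ell g\|.
\end{equation}
With $\ell=\infty$, this proves \eqref{eq:halfcut}.

Now let $I=(a,b]$ and $\ell=|I|$. Apply \eqref{eq:hilbert} with $y=b$ and with
$P_If$ in place of $f$. For $p\ge\ell$ we have
$\Phi(p)=\sigma:=\sum_{n\in I}f(n)$, and
$\sum_{p\ge\ell}\nu_\ell^+(p)\le Ch(\ell)$. Hence
\[
\sum_p\nu_\ell^+(p)|\Phi(p)|^2\le\|F_b^\ell f\|^2+Ch(\ell)|\sigma|^2.
\]
Split $\sigma$ at a point $x\in I$ and average over $x$. Since
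$\nu_\ell(d)\ge h(\ell)/\ell$ for $d\le\ell$,
\[
h(\ell)|\sigma|^2\le\frac{2h(\ell)}\ell\sum_{x\in I}
\Bigl(\Bigl|\sum_{a<n\le x}f(n)\Bigr|^2+\Bigl|\sum_{x<n\le b}f(n)\Bigr|^2\Bigr)
\le2\|F^\ell_{\partial I}f\|^2.
\]
The coupling across $a$ is estimated in the same way, by reflection. As
$\ell\le R$, this bounds the first term in \eqref{eq:cut}. The bound for the
second follows from $[P_I,J]=P_IJP_{I^c}-P_{I^c}JP_I$ and the symmetry of $J$.
\end{proof}

\end{document}
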